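\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\fa}{\mathfrak a}
\newcommand{\kL}{k_{\mathrm L}}
\newcommand{\kH}{k_{\mathrm H}}
\newcommand{\kF}{k_{\mathrm F}}
\newcommand{\TF}{T_{\mathrm F}}
\newcommand{\dH}{\delta_{\mathrm H}}
\newcommand{\rH}{\mathrm H}
\newcommand{\rW}{\mathrm W}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
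\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sw}{\mathsf w}
\newcommand{\sj}{\mathsf j}
\newcommand{\sG}{\mathsf G}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\de}{\,\mathrm d}
\newcommand{\db}{\,\bar{\mathrm d}}
\newcommand{\ev}[1]{\langle #1\rangle}
\renewcommand{\rho}{\varrho}

\begin{document}

\title{Second order expansion of the free energy of the dilute Fermi gas at temperatures comparable to the Fermi temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional dilute Fermi gas in the thermodynamic limit, at temperatures up to any fixed multiple of the Fermi temperature. The interaction is repulsive and has finite range; hard spheres are allowed. We prove matching upper and lower bounds for the specific free energy to second order in the scattering length. This establishes a formula predicted by Lee and Yang in 1957. The second order coefficient is an explicit function of the temperature and the spin densities. Its low temperature behavior yields the effective mass predicted by Abrikosov, Khalatnikov and Galitskii.
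\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

A gas of fermions that repel each other at distances much shorter than their mean spacing is the simplest microscopic model of a Fermi liquid. Its thermodynamics is expected to be universal: to second order, the interaction should enter only through its scattering length $\fa$. The predictions go back to 1957. Huang and Yang \cite{HY} computed the ground state energy of a gas of hard spheres to order $\fa^2$. Lee and Yang \cite{LY57,LY59} found the corresponding expansion at positive temperature, where the second order coefficient is a nontrivial function of the fugacity. Shortly afterwards, Abrikosov and Khalatnikov \cite{AK} and Galitskii \cite{Gal} predicted that the effective mass, which governs the thermodynamics at low temperatures, first deviates from the bare mass at the same order.

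At zero temperature, the first order term was established in \cite{LSS} for a class of potentials that includes hard spheres. Another proof, based on unitary transformations with quartic generators, was given in \cite{FGHP} and refined in \cite{Gia}. The Huang--Yang formula was proved by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2} for square integrable potentials, and by Chen, Wu and Zhang \cite{CWZ} for smooth ones. A second order upper bound in two dimensions can be found in \cite{HSS}.

Less is known at positive temperature. For a gas of density $\rho$ the natural scale is the Fermi temperature $\TF$, which is of order $\rho^{2/3}$. Seiringer \cite{Sei} proved the first order expansion for $T\le C\TF$; see \cite{LS1,LS2} for the leading correction in the spin-polarized gas. The closest earlier result to ours is the second order expansion in \cite{CWZ}. It requires a smooth potential and $T\le C(\rho\fa^3)^{\alpha}\TF$ with $\alpha>1/6$. In that range the temperature dependence of the second order coefficient is invisible. At the other end, the cluster expansion of \cite{Gin} requires a small fugacity. To our knowledge, the formula of Lee and Yang has remained open in the regime where $T$ is comparable to $\TF$, even for smooth potentials.

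For bosons in the Gross--Pitaevskii limit, corrections beyond first order at temperatures comparable to the critical one were obtained, as an upper bound, by Boccato, Deuchert and Stocker \cite{BDS}. Their trial state starts from a thermal state of an effective theory for the low momenta. It is then dressed with a quartic operator, which scatters two particles of low momentum into two particles of high momentum with an amplitude given by the scattering solution. This renormalizes the interaction, and the entropy lost in the process is shown to be negligible. A related construction appears in \cite{Yin}. For extensions to hard cores and to the thermodynamic limit (at first order) we refer to \cite{CD} and \cite{BBCD}, respectively.

Here we use this idea to prove the Lee--Yang formula, uniformly for $0\le T\le C\TF$ and for all spin polarizations. Three further ingredients are needed. First, we exponentiate the quartic operator and compute its effect on the energy of an \emph{arbitrary} translation-invariant state. The same dressing then also gives the lower bound. Second, we treat hard cores with a Jastrow factor whose normalization is restored locally, by \emph{deleting} particles at random. This preserves the trace and costs little entropy, in any volume. Third, the effective Hamiltonian cannot be taken quadratic, because scattering among the thermally occupied modes contributes at second order. We compute its free energy from the KMS condition, with errors that are uniform in the temperature.

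\subsection{Notation}

The letters $C,c$ denote positive constants. They may depend on the number $q$ of spin states, on the constant $T_0$ in Theorem~\ref{thm:main}, and on an upper bound for the ratio of the range of the interaction to $\fa$. Constants that appear as exponents are absolute. From Section~\ref{sec:trial} on we use units in which $\rho=1$. There, $A\lesssim B$ means $A\le C|\ln\fa|^{C}B$, and $\cO(B)$ stands for a quantity whose modulus is $\lesssim B$. All estimates hold for $\fa$ small enough and for a side length $L$ large enough. The threshold for $L$ may depend on all other parameters, including $T$ and the potential.

We write $\hat u(p)=\int_{\R^3}e^{-\ii px}u(x)\de x$, $\db p=(2\pi)^{-3}\de p$ and $\ev{x}=(1+|x|^2)^{1/2}$. For a state $\Gamma$ and an operator $X$ we set $\ev{X}_\Gamma=\tr[X\Gamma]$ and $\|X\|_\Gamma=\ev{X^*X}_\Gamma^{1/2}$. The operator norm is $\|X\|$, so that $\|YX\|_\Gamma\le\|Y\|\,\|X\|_\Gamma$.

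\subsection{Fock space and Hamiltonian}

Let $\Lambda=\R^3/L\mathbb Z^3$ and $\Lambda^*=(2\pi/L)\mathbb Z^3$, and let $\mathscr F$ be the fermionic Fock space over $L^2(\Lambda;\mathbb C^q)$ with $q\ge2$. The operator $a_{p,\sigma}$ annihilates a particle with momentum $p\in\Lambda^*$ and spin $\sigma\in\{1,\dots,q\}$. We view $\psi_\sigma(x)=L^{-3/2}\sum_p e^{\ii px}a_{p,\sigma}$ as a periodic distribution on $\R^3$. For a real function $u$ we write $a_\sigma(u)=\int_{\R^3}u(y)\psi_\sigma(y)\de y$. The number operators are $\cN_\sigma$ and $\cN=\sum_\sigma\cN_\sigma$.

The interaction is a radial measurable function $v:\R^3\to[0,\infty]$ that vanishes for $|x|>R_0$. Its scattering length $\fa$ is defined in Appendix~\ref{app:scatt}. On the $n$-particle sector the Hamiltonian is
\begin{equation}
\cH_v=\cK+\cV_v=\sum_{i=1}^n-\Delta_i+\sum_{i<k}v(x_i-x_k),
\end{equation}
where differences are taken on the torus. It is understood as a quadratic form on the functions in $H^1$ with finite potential energy.

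\subsection{Free energy and Gibbs variational principle}

Fix spin densities $\rho_1,\dots,\rho_q>0$ and let $\rho=\sum_\sigma\rho_\sigma$. With $S(\Gamma)=-\tr[\Gamma\ln\Gamma]$, the free energy at temperature $T\ge0$ is
\begin{equation}\label{eq:F}
F(T,L)=\inf\big\{\cF(\Gamma)\ \big|\ \ev{\cN_\sigma}_\Gamma=\rho_\sigma L^3\text{ for all }\sigma\big\},\qquad \cF(\Gamma)=\ev{\cH_v}_\Gamma-TS(\Gamma).
\end{equation}
If $T>0$ and $v$ is bounded, the infimum is attained by the Gibbs state of $\cH_v-\sum_\sigma\mu_\sigma\cN_\sigma$ for suitable chemical potentials $\mu_\sigma$. The specific free energy is $f(T)=\lim_{L\to\infty}L^{-3}F(T,L)$. For the existence of the limit and the equivalence of ensembles we refer to \cite{Rob,Rue}. We do not need these facts, since our bounds hold for the upper and the lower limit.

\subsection{The ideal Fermi gas}

Let $n(E)=(1+e^{E/T})^{-1}$. The momentum distributions of the ideal gas are $n_\sigma(p)=n(p^2-\mu^0_\sigma)$, where $\mu_\sigma^0$ is fixed by $\int n_\sigma(p)\db p=\rho_\sigma$. Its specific free energy is
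\begin{equation}
f_0(T)=\sum_\sigma\Big[\mu^0_\sigma\rho_\sigma-T\int\ln\big(1+e^{-(p^2-\mu_\sigma^0)/T}\big)\db p\Big].
\end{equation}
The second order coefficient in our expansion will be
\begin{equation}\label{eq:f2}
f_2(T)=\frac1{\pi^4}\sum_{\sigma\ne\tau}\int_0^\infty\!\!\int_0^\infty h_\sigma(x)\,h_\tau(y)\,h_\sigma(x+y)\de x\de y,
\quad h_\sigma(x)=\int_0^\infty n(k^2+x-\mu^0_\sigma)\de k.
\end{equation}
Both $f_0$ and $f_2$ extend continuously to $T=0$. By scaling, $f_2$ is $\rho^{7/3}$ times a function of $T\rho^{-2/3}$ and of the ratios $\rho_\sigma/\rho$. If all spin densities are equal we write $\kF=(6\pi^2\rho/q)^{1/3}$ and $\TF=\kF^2$. In this case the Sommerfeld expansion reads
\begin{equation}\label{eq:sommerfeld}
f_0(T)-f_0(0)=-\frac{q}{24}\,\kF T^2\,(1+o(1))\qquad\text{as }T/\TF\to0.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Let $v:\R^3\to[0,\infty]$ be radial and measurable, with range at most $R_0$ and scattering length $\fa>0$, and let $T_0>0$. Then there is $C>0$, depending only on $q$, $T_0$ and $R_0/\fa$, such that
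\begin{equation}\label{eq:main}
\Big|f(T)-f_0(T)-8\pi\fa\sum_{\sigma<\tau}\rho_\sigma\rho_\tau-\fa^2f_2(T)\Big|\le C\fa^2\rho^{7/3}(\rho\fa^3)^{\delta}
\end{equation}
whenever $\rho\fa^3\le1/C$ and $0\le T\le T_0\rho^{2/3}$.
\end{theorem}

The four terms on the l.h.s. of \eqref{eq:main} are of the orders $\rho^{5/3}$, $\rho^{5/3}$, $\fa\rho^2$ and $\fa^2\rho^{7/3}$. The first order term does not depend on $T$. Hence $\fa^2f_2$ gives the leading effect of the interaction on the temperature dependence of $f$. The next proposition describes it at low temperatures.

\begin{proposition}\label{prop:lowT}
Assume that $\rho_\sigma=\rho/q$ for all $\sigma$. As $T/\TF\to0$,
\begin{equation}\label{eq:lowT}
f_2(T)=\frac{q(q-1)}{\pi^4}\,\kF^7\bigg[\frac{2(11-2\ln2)}{105}-\frac{\pi^2(7\ln2-1)}{45}\,\frac{T^2}{\TF^2}+o\Big(\frac{T^2}{\TF^2}\Big)\bigg].
\end{equation}
\end{proposition}

Together, these statements allow us to compare our result with Fermi liquid theory.

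\begin{corollary}\label{cor:mass}
Let $v$ be as in Theorem~\ref{thm:main} and let $\rho_\sigma=\rho/q$ for all $\sigma$. In the combined limit $\rho\to0$, $T/\TF\to0$ with $(\rho\fa^3)^{-\delta}(T/\TF)^2\to\infty$ we have
\begin{equation}\label{eq:mass}
\frac{f(T)-f(0)}{f_0(T)-f_0(0)}=1+(q-1)\,\frac{8(7\ln2-1)}{15\pi^2}\,(\kF\fa)^2\,(1+o(1)).
\end{equation}
\end{corollary}

\begin{remark}
\begin{enumerate}[(a)]
\item The first order term in \eqref{eq:main} is the one found in \cite{Sei}. At $T=0$, \eqref{eq:main} and \eqref{eq:lowT} reduce to the Huang--Yang formula, compare with \cite{GHNS2,CWZ}. The new contribution is the temperature-dependent coefficient $f_2(T)$. At fixed densities, its value at $T=0$ remains correct to leading order for all $T\ll\TF$.
\item If the fugacities $z_\sigma=e^{\mu^0_\sigma/T}$ are smaller than one, we can expand \eqref{eq:f2} and find
\[
f_2(T)=-\frac{T^{7/2}}{8\pi^{5/2}}\sum_{\sigma\ne\tau}\ \sum_{r,s,t\ge1}\frac{(-z_\sigma)^{r+t}(-z_\tau)^s}{\sqrt{rst}\,(r+t)(s+t)}.
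\]
This is the triple series in the formula of Lee and Yang \cite{LY57,LY59}. Eq.~\eqref{eq:f2} is its analytic continuation to all positive fugacities.
\item In Landau's theory, the l.h.s. of \eqref{eq:mass} is the ratio of the effective mass to the bare mass. For $q=2$ the r.h.s. is the value predicted in \cite{AK,Gal}. Corollary~\ref{cor:mass} concerns a window of temperatures. We make no claim about the limit $T\to0$ at fixed $\kF\fa$.
\item We have not tried to optimize $\delta$. The next term is expected to be of the order $\fa^3\rho^{8/3}$, which would correspond to $\delta=1/3$.
\item Besides the dressing of \cite{BDS}, several of our tools have precursors. Unitary transformations with quartic generators were applied to fermions in \cite{FGHP,LS2,CWZ}. Squares like those in Section~\ref{sec:energy} are completed in \cite{FS,Bro,GHNS2}. Softening a potential with a Jastrow factor is a device from \cite{BCOPS,FGJMO,HSS}; see \cite{BBCOS} for a different way to handle its normalization in large boxes. Our deletion of particles is modeled on Mat\'ern's thinning of point processes \cite{Mat}. The starting point of Section~\ref{sec:eff} is a version of the Galitskii--Migdal formula \cite{GM}.
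\end{enumerate}
\end{remark}

\subsection{Organization of the article}

Section~\ref{sec:trial} introduces the effective Hamiltonian, the dressing and the trial state, and contains the basic estimates for them. In Section~\ref{sec:energy} we compute the energy of a general dressed state and bound that of the trial state. The entropy of the trial state is treated in Section~\ref{sec:entropy}, and the free energy of the effective Hamiltonian in Section~\ref{sec:eff}. The main results are proved in Section~\ref{sec:proof}. Appendix~\ref{app:scatt} collects facts about the scattering equation. In Appendix~\ref{app:f2} we study $f_2$ and prove Proposition~\ref{prop:lowT}.

\section{The trial state}\label{sec:trial}

By rescaling lengths we may assume $\rho=1$. Then $\fa$ is the small parameter and $R_0\le C\fa$. Until Section~\ref{sec:proof} we assume $0<T\le T_0$.

\subsection{Definition of the trial state}

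Let $0<\dH\le1/5$ be an absolute constant. It will be chosen small enough for a finite number of conditions of the form $\kH^C\le\fa^{-c}$, with absolute $C$ and $c$, to hold. We set
\begin{equation}
\kL=|\ln\fa|,\qquad\kH=\fa^{-\dH},\qquad\omega=\fa\kH^{-1/2},\qquad g=8\pi\fa,
\end{equation}
and define
\begin{equation}
P_\rH=\{p\in\Lambda^*\mid|p|>\kH/2\},\qquad P_\rW=\{p\in\Lambda^*\mid|p|\le3\kH\}.
\end{equation}
We write $\psi^\rH_\sigma$ and $\psi^\rW_\sigma$ for the parts of $\psi_\sigma$ with momenta in these sets. Similarly, $\cK_\rH$ is the part of $\cK$ with momenta in $P_\rH$.

Fix a radial function $\theta\in C_c^\infty(\R^3)$ with $0\le\theta\le1$, $\theta(p)=1$ for $|p|\le1$ and $\theta(p)=0$ for $|p|\ge2$. Let $\chi$ and $\tilde\chi$ have the Fourier transforms $\theta(\cdot/\kL)$ and $\theta(\cdot/4\kL)$. A pair of particles with low momenta is annihilated by
\begin{equation}
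D_{\sigma\tau}(z)=b_\tau(z)b_\sigma(z),\qquad\text{where }b_\sigma=\chi*\psi_\sigma.
\end{equation}
The operators $b$, $D$ and their first two derivatives have norm $\lesssim1$, and $\tilde\chi*D=D$. For a real even function $u$ we define
\begin{equation}
u_z(x,y)=u(x-y)\,\tilde\chi\Big(\frac{x+y}2-z\Big),\qquad A^u_{\sigma\tau}(z)=\int_{\R^6}u_z(x,y)\psi_\tau(y)\psi_\sigma(x)\de x\de y.
\end{equation}
Both $D_{\sigma\tau}$ and $A^u_{\sigma\tau}$ are antisymmetric in $\sigma,\tau$. We omit spin indices when they play no role. With the notation $\sP[X,Y]=\sum_{\sigma<\tau}\int_\Lambda X_{\sigma\tau}(z)^*Y_{\sigma\tau}(z)\de z$ we have
\begin{equation}\label{eq:PAD}
\sP[A^u,D]=\frac1{L^3}\sum_{\sigma<\tau}\ \sum_{p_1+p_2=p_3+p_4}\hat u\Big(\frac{p_3-p_4}2\Big)\theta\Big(\frac{p_1}{\kL}\Big)\theta\Big(\frac{p_2}{\kL}\Big)\,a^*_{p_3,\sigma}a^*_{p_4,\tau}a_{p_2,\tau}a_{p_1,\sigma}.
\end{equation}

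\paragraph{The undressed state.}
Let $\hat U=g\,\theta(\cdot/\kH)$ and $\iota_j=\int\theta(k/\kH)^j(2k^2)^{-1}\db k\le C\kH$. The effective interaction is
\begin{equation}\label{eq:W}
\cW=\sP[A^U,D]+\sP[D,A^U]-(g-g^2\iota_2)\,\sP[D,D].
\end{equation}
It depends on $v$ only through $\fa$. It has the form \eqref{eq:PAD}, with the product of the three scalar factors replaced by a real kernel $\sw(p_1,p_2;p_3,p_4)$. This kernel is the restriction of a smooth function on $\R^{12}$ that is supported in $\{|p_i|\le3\kH\}$ and whose derivatives of any order are bounded by a constant times $\fa$. It is invariant under $(p_1,p_2)\leftrightarrow(p_3,p_4)$ and under $(p_1,p_3)\leftrightarrow(p_2,p_4)$. If $|p_1|,|p_2|\le\kL$ and $p_1+p_2=p_3+p_4$, then
\begin{equation}\label{eq:wlow}
\sw=g\,\theta\Big(\frac{p_3-p_4}{2\kH}\Big)+g^2\iota_2\,\theta\Big(\frac{p_3}{\kL}\Big)\theta\Big(\frac{p_4}{\kL}\Big).
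\end{equation}
In particular, $\sw=g+g^2\iota_2$ if all four momenta are at most $\kL$.

For $s\in[0,1]$, let $G_s$ be the Gibbs state of $\cK+s\cW-\sum_\sigma\mu_\sigma\cN_\sigma$. The chemical potentials $\mu_\sigma=\mu_\sigma(s)$ are chosen such that the densities equal $\rho_\sigma$. The state $G=G_1$ minimizes
\[
\cF_\eff(\Gamma)=\ev{\cK+\cW}_\Gamma-TS(\Gamma)
\]
at these densities, and we denote the minimum by $F_\eff$. Note that $G_s$ is the product of a state on the modes in $P_\rW$ and the free Gibbs state on the other modes.

\paragraph{The dressing.}
For a \emph{bounded} potential $v$ with scattering solution $\phi_v$, let $w$ be the high momentum part of $1-\phi_v$:
\begin{equation}\label{eq:w}
\hat w(k)=\frac{\widehat{v\phi_v}(k)}{2k^2}\big(1-\theta(k/\kH)\big).
\end{equation}
We define
\begin{equation}
B=\sP[D,A^w]-\sP[A^w,D].
\end{equation}
By \eqref{eq:PAD}, the second term is the fermionic analogue of the correlation operator in \cite{BDS}. Both particles annihilated by $A^w$ have momenta in $P_\rH$, and both particles annihilated by $A^U$ have momenta in $P_\rW$.

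We call a state \emph{admissible} if it commutes with translations and with all $\cN_\sigma$, has the densities $\rho_\sigma$, and satisfies $\ev{\cN^j(1+\cK)}_\Gamma<\infty$ for all $j$. The Gibbs states above are admissible. The operator $B$ is anti-Hermitian and commutes with translations and with all $\cN_\sigma$. On the $n$-particle sector it is a sum over pairs of a finite rank operator with range in $H^1$. Hence $[\nabla_1,B]$ has norm at most a constant times $n$ (for fixed $L$), and $e^{tB}$ maps admissible states to admissible states. Given an admissible state $\Gamma_0$, we write
\begin{equation}
\Gamma_t=e^{tB}\Gamma_0e^{-tB},\qquad\alpha_t(X)=e^{-tB}Xe^{tB},\qquad0\le t\le1.
\end{equation}

\paragraph{The hard core.}
Now let $v$ be as in Theorem~\ref{thm:main}, and let $R=2R_0$. Lemma~\ref{lem:soft} provides a bounded potential $\tilde v$ with range $2R$, scattering length $\fa$ and $\int\tilde v\le2g$. The function $\sj=\phi_v/\phi_{\tilde v}$ takes values in $[0,1]$ and equals $1$ for $|x|\ge2R$. We construct $B$ from $\tilde v$ and take $\Gamma_0=G$. We would like to multiply $\Gamma_1$ by the Jastrow factor $\prod_{i<k}\sj(x_i-x_k)$, but this reduces the trace by a factor exponential in the volume. We proceed instead as follows.

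Given $x_1,\dots,x_n$, draw a random graph on $\{1,\dots,n\}$ in which each edge $\{i,k\}$ is present, independently, with probability $1-\sj(x_i-x_k)^2$. For $I\subset\{1,\dots,n\}$, let $\vartheta_I\ge0$ be the square root of the probability that $I$ is the set of non-isolated vertices. Then $\sum_I\vartheta_I^2=1$. For $i\notin I$ we have
\begin{equation}\label{eq:factor}
\vartheta_I=\mathsf J_i\,\vartheta_I^{(i)},\qquad\mathsf J_i=\prod_{k\ne i}\sj(x_i-x_k),\qquad\sum_{I\not\ni i}\big(\vartheta_I^{(i)}\big)^2=1,
\end{equation}
where $\vartheta^{(i)}_I$ is the same quantity for the configuration without $x_i$. We define $\cT:\mathscr F\to\mathscr F\otimes\mathscr F$ by
\begin{equation}
(\cT\Psi)^{(n-l,\,l)}=\binom nl^{1/2}\vartheta_{\{n-l+1,\dots,n\}}\,\Psi^{(n)}.
\end{equation}
This function is antisymmetric in its first $n-l$ and in its last $l$ variables, and $\cT$ is an isometry. Our trial state $\Gamma$ and the state $\Gamma^{\mathrm{del}}$ of the deleted particles are the two marginals
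\begin{equation}\label{eq:trial}
\Gamma=\tr_2\big[\cT e^BGe^{-B}\cT^*\big],\qquad\Gamma^{\mathrm{del}}=\tr_1\big[\cT e^BGe^{-B}\cT^*\big].
\end{equation}

\subsection{Preparatory lemmas}

For an admissible state $\Gamma'$ the quantities
\[
\nu(\Gamma')^2=\sum_\sigma\|\psi^\rH_\sigma(x)\|_{\Gamma'}^2,\qquad\kappa(\Gamma')^2=\sum_\sigma\|\nabla\psi^\rH_\sigma(x)\|^2_{\Gamma'}=L^{-3}\ev{\cK_\rH}_{\Gamma'}
\]
do not depend on $x$, and $\nu\le\min\{1,2\kappa/\kH\}$.

The norm of $a_\sigma(u)$ is the $L^2(\Lambda)$-norm of the periodization of $u$. Decomposing $\R^3$ into unit cubes, we see that it is at most $C\|\ev{\cdot-x}^2u\|_2$ for every $x$. Let $\|u\|_*=\|\ev{\cdot}^6u\|_2$. Since $|\tilde\chi(x)|\lesssim\ev x^{-4}$, we obtain
\begin{equation}\label{eq:kernel}
\|a_\sigma(u_z(x,\cdot))\|\lesssim\ev{x-z}^{-4}\|u\|_*.
\end{equation}
Writing $A^u_{\sigma\tau}(z)=\int a_\tau(u_z(x,\cdot))\psi_\sigma(x)\de x$, we conclude that
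\begin{equation}\label{eq:Abound}
\|A^u(z)X\|_{\Gamma'}\lesssim\|u\|_*\sup_{x,\sigma}\|\psi_\sigma(x)X\|_{\Gamma'}.
\end{equation}
For $u=w$ we may replace $\psi$ by $\psi^\rH$ on the r.h.s. By Lemma~\ref{lem:w}, $\|w\|_*\lesssim\omega$ and $\|U\|_*\lesssim\fa\kH^{3/2}$.

\subsubsection*{Properties of the states $G_s$}

Let $c_\sigma$ be the convolution of $\psi_\sigma$ with the function whose Fourier transform is $\theta(\cdot/3\kH)$. A \emph{local polynomial} is an operator-valued function
\[
X(x)=\int c^{\#}_{\sigma_1}(x+y_1)\cdots c^{\#}_{\sigma_j}(x+y_j)\de\pi,
\]
where each $c^\#$ is $c$ or $c^*$, and $\pi$ is a complex measure on the shifts $y_i$, the spins and the choices of $\#$. We denote the total variation of $\pi$ by $|X|$ and set $X_p=L^{-3/2}\int_\Lambda e^{-\ii px}X(x)\de x$. Only degrees $j\le8$ will occur.

\begin{lemma}\label{lem:local}
Let $X,Y$ be local polynomials.
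\begin{enumerate}[(a)]
\item We have $\|X(x)\|\le C\kH^C|X|$. Moreover, $\cW=\int_\Lambda W(x)\de x$ for a local polynomial $W$ with $|W|\lesssim\fa\kH^C$.
\item The commutator $[X(x),\cW]$ is a local polynomial of size $\lesssim\fa\kH^C|X|$. The evolution of $X(x)$ under $\cK-\sum_\sigma\mu_\sigma\cN_\sigma$ for a time $t$ is a local polynomial of size $\lesssim(\kH\ev t)^C|X|$, for any $\mu_\sigma$.
\item If $X,Y$ have odd degree and $p\in\Lambda^*$, there is a local polynomial $Z$ with $|Z|\le C|X||Y|$ such that $\{X_p^*,Y_p\}$ and $Z(0)$ have the same expectation in every translation-invariant state.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $\|c_\sigma(x)\|\le C\kH^{3/2}$. For the second we write $\sw$ as a Fourier integral on $\R^{12}$. The $L^1$-norm of its Fourier transform is at most $C\|\sw\|_{H^7}\le C\fa\kH^6$.

The anticommutator of two odd monomials, and the commutator of any monomial with an even one, is a sum of terms in which two factors are replaced by their anticommutator. We have $\int_\Lambda|\{c_\sigma(x),c_\sigma^*(y)\}|\de y\le C$. This proves the first part of (b). It also proves (c), with $Z(0)=\int_\Lambda e^{\ii py}\{X(y)^*,Y(0)\}\de y$. Finally, up to a phase, the free evolution convolves $c_\sigma$ with the function whose Fourier transform is $e^{\pm\ii tp^2}\theta(p/6\kH)$. Its $L^1$-norm is at most $C(1+\kH^2|t|)^2$.
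\end{proof}

Fix $s\in[0,1]$. On the operators of the Fock space over the finitely many modes $|p|\le6\kH$ we define
\[
(X,Y)=\ev{X^*Y+YX^*}_{G_s},\qquad\|X\|_+=(X,X)^{1/2},\qquad\cL X=\Big[X,\cK+s\cW-\sum_\sigma\mu_\sigma\cN_\sigma\Big].
\]
Let $E_i$ and $g_i\propto e^{-E_i/T}$ be the eigenvalues of the Hamiltonian and of $G_s$ on these modes. In the eigenbasis, $(X,Y)=\sum_{i,j}(g_i+g_j)\overline{X_{ij}}Y_{ij}$ and $(\cL X)_{ij}=(E_j-E_i)X_{ij}$. Hence $\cL$ is self-adjoint. Since $g_j/(g_i+g_j)=n(E_j-E_i)$, the KMS condition takes the form
\begin{equation}\label{eq:KMS}
\ev{X^*Y}_{G_s}=(X,n(\cL)Y).
\end{equation}
Let $\epsilon_{p\sigma}=p^2-\mu_\sigma$ and $J_{p\sigma}=[a_{p,\sigma},\cW]$, which vanishes for $p\notin P_\rW$. Then $(\cL-\epsilon_{p\sigma})a_{p,\sigma}=sJ_{p\sigma}$, and therefore
\begin{equation}\label{eq:xi}
\xi_{p\sigma}:=\big(n(\cL)-n(\epsilon_{p\sigma})\big)a_{p,\sigma}=s\,\gamma_{\epsilon_{p\sigma}}(\cL)J_{p\sigma},\qquad\gamma_\epsilon(E)=\frac{n(E)-n(\epsilon)}{E-\epsilon}.
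\end{equation}
Uniformly in $T$ we have
\begin{equation}\label{eq:gamma}
|\gamma_\epsilon(E)|\le\frac{C}{\max\{|E|,|\epsilon|\}},\qquad|\partial_E^j\gamma_\epsilon(E)|\le C_j|E|^{-1-j}.
\end{equation}
To see this, note that $|n^{(j)}(E)|\le C_j|E|^{-j}$. If $|E-\epsilon|\ge|E|/2$ we differentiate the quotient, and otherwise we use $\gamma_\epsilon(E)=\int_0^1n'(\epsilon+t(E-\epsilon))\de t$. This proves the second bound. The first one follows from the case $j=0$ and the symmetry of $\gamma$ in $E$ and $\epsilon$.

\begin{lemma}\label{lem:occ}
Uniformly in $s\in[0,1]$ we have $\mu_\sigma\le C$, $\|J_{p\sigma}\|_+\lesssim\fa\kH^C$ and
\begin{gather}
L^{-3}\sum_p\|\xi_{p\sigma}\|_+\lesssim\fa\kH^C,\qquad\int|n(\epsilon_{p\sigma})-n_\sigma(p)|\db p\lesssim\fa\kH^C,\label{eq:occ1}\\
L^{-3}\sum_{|p|>\kL}\ev{a^*_{p,\sigma}a_{p,\sigma}}_{G_s}\lesssim\fa^2\kH^C.\label{eq:occ2}
\end{gather}
\end{lemma}

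\begin{proof}
For $p\in P_\rW$, $J_{p\sigma}$ is a Fourier mode of $[c_\sigma(x),\cW]$. The bound on its norm thus follows from Lemma~\ref{lem:local}. By \eqref{eq:xi}, \eqref{eq:gamma} and $\|a_{p,\sigma}\|_+=1$,
\[
\|\xi_{p\sigma}\|_+\le\min\big\{1,\,C\|J_{p\sigma}\|_+/|\epsilon_{p\sigma}|\big\}.
\]
For any value of $\mu_\sigma$ and $t\ge\fa$, the number of $p\in P_\rW$ with $|\epsilon_{p\sigma}|\le t$ is at most $CL^3\kH t$. A dyadic decomposition gives the first bound in \eqref{eq:occ1}.

By \eqref{eq:KMS}, $\ev{a^*_{p,\sigma}a_{p,\sigma}}_{G_s}=n(\epsilon_{p\sigma})+(a_{p,\sigma},\xi_{p\sigma})$. Summing over $p$ yields $L^{-3}\sum_pn(\epsilon_{p\sigma})=\rho_\sigma+\cO(\fa\kH^C)$. This implies $\mu_\sigma\le C$, and we may then replace the sum by an integral. The second bound in \eqref{eq:occ1} follows because $n(\epsilon_{p\sigma})-n_\sigma(p)$ has a fixed sign.

Finally, let $|p|>\kL$, so that $\epsilon_{p\sigma}\ge p^2/2$. Chebyshev's inequality for the spectral measure of $\cL$ in $a_{p,\sigma}$ gives
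\[
\ev{a^*_{p,\sigma}a_{p,\sigma}}_{G_s}\le n(\epsilon_{p\sigma}/2)+4\|J_{p\sigma}\|_+^2/\epsilon_{p\sigma}^2.
\]
This proves \eqref{eq:occ2}, as $e^{-c\kL^2}$ is smaller than any power of $\fa$.
\end{proof}

The effective free energy controls the kinetic energy at high momenta.

\begin{lemma}\label{lem:coercive}
Every admissible state $\Gamma'$ satisfies
\[
\kappa(\Gamma')^2\le4L^{-3}\big(\cF_\eff(\Gamma')-F_\eff\big)+\cO(\fa^2\kH).
\]
\end{lemma}

\begin{proof}
Let $\cW_<$ and $A^U_<$ be the parts of $\cW$ and $A^U$ that contain no momentum from $P_\rH$. The difference $A^U-A^U_<$ is a sum of two terms, each with a factor $\psi^\rH$. As in \eqref{eq:Abound}, we find $\|A^U-A^U_<\|_{\Gamma'}\lesssim\fa\kH^{3/2}\nu\lesssim\fa\kH^{1/2}\kappa$. Thus
\[
L^{-3}|\ev{\cW-\cW_<}_{\Gamma'}|\le\kappa^2/4+\cO(\fa^2\kH).
\]
With $\mu_\sigma=\mu_\sigma(1)$ it follows that
\begin{multline*}
\cF_\eff(\Gamma')-L^3\sum_\sigma\mu_\sigma\rho_\sigma-L^3\kappa^2/4\\
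\ge\Big\langle\cK-\tfrac12\cK_\rH+\cW_<-\sum_\sigma\mu_\sigma\cN_\sigma\Big\rangle_{\Gamma'}-TS(\Gamma')+L^3\cO(\fa^2\kH).
\end{multline*}
In the operator on the r.h.s., the modes in $P_\rH$ are free and decoupled from the others. Their grand potential is at least $-L^3e^{-c\kH^2}$, because $\mu_\sigma\le C$. The grand potential of the other modes is at least that of $\cK+\cW$. Indeed, their Gibbs state, with the modes in $P_\rH$ left empty, is a trial state for the latter. The grand potential of $\cK+\cW$ equals $F_\eff-L^3\sum_\sigma\mu_\sigma\rho_\sigma$, which proves the claim.
\end{proof}

\subsubsection*{Properties of the states $\Gamma_t$}

The canonical anticommutation relations give $[\psi_\sigma(x),B]=e_\sigma(x)-d_\sigma(x)$ with
\begin{equation}\label{eq:de}
d_\sigma(x)=\sum_\tau\int_{\R^3}a_\tau^*(w_z(x,\cdot))D_{\sigma\tau}(z)\de z,\quad
e_\sigma(x)=\sum_\tau\int_{\R^3}\chi(x-z)\,b_\tau^*(z)A^w_{\sigma\tau}(z)\de z.
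\end{equation}
As functions of $x$, $d_\sigma$ contains only momenta in $P_\rH$ and $e_\sigma$ only momenta $|p|\le2\kL$. Hence $[\psi^\rH_\sigma,B]=-d_\sigma$ and $[b_\sigma,B]=\chi*e_\sigma$. We also need the anticommutators
\begin{align*}
\Xi_{\sigma\tau}(x,y)&=\{\psi_\tau(y),d_\sigma(x)\}=\sum_{l\in L\mathbb Z^3}w(x-y-l)\,D_{\sigma\tau}\Big(\frac{x+y+l}2\Big),\\
\Upsilon_{\sigma\tau}(x,y)&=\{\psi_\tau(y),e_\sigma(x)\}=\sum_{l\in L\mathbb Z^3}\int_{\R^3}\chi(x-z)\chi(z-y-l)A^w_{\sigma\tau}(z)\de z.
\end{align*}
They commute with all annihilation operators, and
\begin{equation}\label{eq:pair}
[\psi_\tau(y)\psi_\sigma(x),B]=-\Xi_{\sigma\tau}(x,y)+\Upsilon_{\sigma\tau}(x,y)+(d_\sigma-e_\sigma)(x)\,\psi_\tau(y)-(d_\tau-e_\tau)(y)\,\psi_\sigma(x).
\end{equation}

\begin{lemma}\label{lem:flow}
Let $\Gamma_0$ be admissible, $\kappa=\kappa(\Gamma_0)$ and $\nu=\sup_t\nu(\Gamma_t)\le1$. Then $\|d(x)\|\lesssim\omega$, $\|\Xi(x,y)\|\lesssim1$, $\nu\lesssim\kappa/\kH+\omega$ and
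\begin{equation}\label{eq:flow}
\|A^w(z)\|_{\Gamma_t}+\|e(x)\|_{\Gamma_t}+\|\Upsilon(x,y)\|_{\Gamma_t}+\|[D(z),B]\|_{\Gamma_t}\lesssim\omega\nu.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $d$ and $\Xi$ follow from \eqref{eq:kernel} and Lemma~\ref{lem:w}. The bound on $\nu$ follows from $\alpha_t(\psi^\rH)=\psi^\rH-\int_0^t\alpha_{t'}(d)\de t'$. The estimate for $A^w$ is \eqref{eq:Abound}, and it implies those for $e$ and $\Upsilon$. For the last one we write $[D_{\sigma\tau},B]=b_\tau(\chi*e_\sigma)+(\chi*e_\tau)b_\sigma$ and use that $A^w$ commutes with the bounded operator $b_\sigma$.
\end{proof}

The last lemma bounds the one-, two- and three-particle densities of the dressed Gibbs state.

\begin{lemma}\label{lem:densities}
Let $\Gamma_0=G$, and let $M_j(t)$ be the essential supremum of $\|\psi_{\sigma_1}(x_1)\cdots\psi_{\sigma_j}(x_j)\|_{\Gamma_t}$ over positions and spins. Then $M_j(t)\lesssim\kH^{3j/2}$ for $j\le3$. Moreover,
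\begin{equation}\label{eq:psib}
\|\psi_\tau(y)\psi_\sigma(x)-b_\tau(y)b_\sigma(x)\|_G\lesssim\fa\kH^C.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\psi^\rW(x)\|\le C\kH^{3/2}$. On the modes outside $P_\rW$, the state $G$ is quasi-free with density at most $e^{-c\kH^2}$. Splitting each $\psi$ accordingly gives the bound on $M_j(0)$. For \eqref{eq:psib} we write the operator as $\psi_\tau(\psi_\sigma-b_\sigma)-b_\sigma(\psi_\tau-b_\tau)$ and split in the same way. We then use $\|\psi-b\|_G\lesssim\fa\kH^C$, which follows from \eqref{eq:occ2}.

In the commutator of $\psi(x_1)\cdots\psi(x_j)$ with $B$ we move the factor $e-d$ to the left. This produces terms in which $d$ or $e$ is followed by $j-1$ fields, and terms in which $\Xi$ or $\Upsilon$ is followed by $j-2$ fields. By \eqref{eq:Abound} and Lemma~\ref{lem:flow}, the norm of the commutator in $\Gamma_t$ is
\[
\lesssim\omega M_j(t)+M_{j-1}(t)+M_{j-2}(t),
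\]
where $M_0\le1$ and $M_{-1}=0$. Duhamel's formula, Gr\"onwall's lemma and induction on $j$ give the claim, provided the $M_j$ are finite. To ensure this, we first replace $G$ by its restriction to $\cN\le n$. There $B$ is bounded, so by the same commutator estimate it is bounded with respect to the norm $\sum_{j\le3}M_j$. The resulting bounds do not depend on $n$, and we let $n\to\infty$ by monotone convergence.
\end{proof}

\section{Bound for the energy}\label{sec:energy}

This section contains two results. The first one shows that the dressing turns $\cH_v$ into $\cK+\cW$ plus a nonnegative term, in any admissible state.

\begin{proposition}\label{prop:identity}
Let $v$ be bounded, let $\Gamma_0$ be admissible, and let $\kappa=\kappa(\Gamma_0)$. Then
\begin{equation}\label{eq:identity}
L^{-3}\ev{\cH_v}_{\Gamma_1}=L^{-3}\ev{\cK+\cW}_{\Gamma_0}+Q+\cO\big(\fa^2\kH^{-1/2}+\kH^{-2}\kappa^2\big),
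\end{equation}
where
\begin{equation}\label{eq:Q}
Q=\frac12\sum_{\sigma,\tau}\int v(r)\,\big\|\psi_\tau(-r/2)\psi_\sigma(r/2)-\phi_v(r)D_{\sigma\tau}(0)\big\|_{\Gamma_1}^2\de r\ge0.
\end{equation}
The constants do not depend on $\|v\|_\infty$.
\end{proposition}

The second result concerns the trial state and allows for hard cores.

\begin{proposition}\label{prop:energy}
Let $v$ be as in Theorem~\ref{thm:main}. The state $\Gamma$ in \eqref{eq:trial} satisfies
\[
\ev{\cH_v}_\Gamma\le\ev{\cK+\cW}_G+L^3\cO(\fa^2\kH^{-1/2}).
\]
\end{proposition}

In Sections~\ref{sec:kin} and \ref{sec:int} we use the setting of Proposition~\ref{prop:identity} and the notation $\nu$ from Lemma~\ref{lem:flow}.

\subsection{Analysis of the kinetic energy}\label{sec:kin}

\begin{lemma}\label{lem:kin}
We have
\begin{align*}
\ev{\cK}_{\Gamma_0}={}&\ev{\cK}_{\Gamma_1}+2\re\ev{\sP[A^{-2\Delta w},D]}_{\Gamma_1}+2\|\nabla w\|_2^2\,\ev{\sP[D,D]}_{\Gamma_1}\\
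&+L^3\cO\big(\omega\nu+\omega^2+\fa^{3/2}\kappa\big).
\end{align*}
\end{lemma}

\begin{proof}
\emph{Low momenta.} The operator $\cK-\cK_\rH$ commutes with $A^w$, and its commutator with $D(z)$ has norm $\lesssim1$. By \eqref{eq:flow}, its expectations in $\Gamma_0$ and $\Gamma_1$ therefore differ by $L^3\cO(\omega\nu)$.

\emph{High momenta.} Let $E_\rH=\sum_\sigma\|\nabla(\psi^\rH_\sigma+d_\sigma)(x)\|^2_{\Gamma_1}$. From $[\psi^\rH,B]=-d$ and an integration by parts in $t$ we get
\begin{equation}\label{eq:duhamel}
\alpha_1\big(\nabla\psi^\rH+\nabla d\big)=\nabla\psi^\rH+\int_0^1t\,\alpha_t\big([\nabla d,B]\big)\de t.
\end{equation}
We have $\nabla d_\sigma(x)=\sum_\tau\int a^*_\tau(w'_{x,z})D_{\sigma\tau}(z)\de z$ with $w'_{x,z}=\nabla_xw_z(x,\cdot)$. The Fourier transform of this function vanishes for $|p|\le\kH/2$. Lemma~\ref{lem:w} and the proof of \eqref{eq:kernel} give
\begin{equation}\label{eq:wprime}
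\|a_\tau(w'_{x,z})\|\lesssim\fa^{1/2}\ev{x-z}^{-4},\qquad\|w'_{x,z}\|_1\lesssim\fa\ev{x-z}^{-4}.
\end{equation}
The commutator $[a_\tau(w'_{x,z}),B]=-\int w'_{x,z}(y)d_\tau(y)\de y$ thus has norm $\lesssim\fa\omega\ev{x-z}^{-4}$, and so does its adjoint $[a^*_\tau(w'_{x,z}),B]$. With \eqref{eq:flow} we obtain $\|[\nabla d,B]\|_{\Gamma_t}\lesssim\fa^{1/2}\omega\nu+\fa\omega\lesssim\fa^{3/2}$. Now \eqref{eq:duhamel} shows
\begin{equation}\label{eq:EH}
|E_\rH-\kappa^2|\lesssim\fa^{3/2}\kappa+\fa^3.
\end{equation}

Next, we expand the square in $L^3E_\rH$. The first term is $\ev{\cK_\rH}_{\Gamma_1}$. The mixed term is twice the real part of the expectation of $\sum_\sigma\int_\Lambda\nabla\psi_\sigma^*\cdot\nabla d_\sigma$. This operator is given by \eqref{eq:PAD} with $u=w$ and with an additional factor
\[
p_3^2+p_4^2=2\Big(\frac{p_3-p_4}2\Big)^2+\frac12(p_1+p_2)^2.
\]
It therefore equals $\sP[A^{-2\Delta w},D]-\frac12\sP[A^w,\Delta D]$. The expectation of the last operator is $L^3\cO(\omega\nu)$.

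In the third term, $\sum_\sigma\int_\Lambda\|\nabla d_\sigma\|_{\Gamma_1}^2$, we bring $a_\tau(w'_{x,z})a^*_{\tau'}(w'_{x,z'})$ to normal order. By \eqref{eq:wprime},
\[
\|a_\tau(w'_{x,z})D\|_{\Gamma_1}\lesssim\|w'_{x,z}\|_1\,\nu\lesssim\fa\nu\ev{x-z}^{-4}.
\]
The normal ordered part is hence $L^3\cO(\fa^2\nu^2)$. To compute the contraction we write $D(z)=L^{-3}\sum_{|P|\le4\kL}e^{\ii Pz}\hat D(P)$, so that $\sP[D,D]=L^{-3}\sum_{\sigma<\tau}\sum_P\hat D_{\sigma\tau}(P)^*\hat D_{\sigma\tau}(P)$. The contraction is the same sum with the weight
\[
\frac1{L^3}\sum_{p\in\Lambda^*}\big(p^2+(P-p)^2\big)\hat w(p-P/2)^2\ \longrightarrow\ 2\|\nabla w\|_2^2+\frac{P^2}2\|w\|_2^2\qquad(L\to\infty).
\]
The convergence is uniform in $|P|\le4\kL$. The contraction thus contributes $2\|\nabla w\|_2^2\ev{\sP[D,D]}_{\Gamma_1}+L^3\cO(\omega^2)$. We combine these results with \eqref{eq:EH} and use $\fa^2\nu^2\le\omega\nu$ and $\fa^3\le\omega^2$.
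\end{proof}

\subsection{Analysis of the effective interaction}\label{sec:int}

\begin{lemma}\label{lem:int}
For $0\le t\le1$ we have $\ev{\sP[D,D]}_{\Gamma_t}=\ev{\sP[D,D]}_{\Gamma_0}+L^3\cO(\omega\nu)$. Moreover,
\[
\ev{\sP[A^U,D]}_{\Gamma_1}=\ev{\sP[A^U,D]}_{\Gamma_0}-\Big(\int Uw\Big)\ev{\sP[D,D]}_{\Gamma_0}+L^3\cO(\fa\omega+\omega\nu).
\]
\end{lemma}

\begin{proof}
Since $B^*=-B$, we have $[X^*Y,B]=[X,B]^*Y+X^*[Y,B]$. The first claim therefore follows from \eqref{eq:flow}.

For the second claim we integrate \eqref{eq:pair} against $U_z(x,y)$, whose $L^1$-norm is at most $C\fa$. The summand $l=0$ in $\Xi$ gives $-(\int Uw)D(z)$, and the sum of the others tends to zero in norm as $L\to\infty$. The terms with $\Upsilon$ and $d$ have norm $\lesssim\fa\omega$ in $\Gamma_t$, by Lemma~\ref{lem:flow} and $\|\psi(x)\|_{\Gamma_t}\le1$. In the terms with $e$ we may replace the remaining field $\psi$ by $\psi^\rW$, because of the Fourier support of $U_z$. This operator commutes with $A^w$ and has norm at most $C\kH^{3/2}$. Hence
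\[
\Big\|[A^U(z),B]+\Big(\int Uw\Big)D(z)\Big\|_{\Gamma_t}\lesssim\fa\omega+\fa\kH^{3/2}\omega\nu.
\]
We also have $\|A^U\|_{\Gamma_t}\|[D,B]\|_{\Gamma_t}\lesssim\fa\kH^{3/2}\omega\nu$, and $\fa\kH^{3/2}\le1$. Integration in $t$ and the first claim complete the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:identity}}

We expand the square in \eqref{eq:Q} and use translation invariance:
\[
L^3Q=\ev{\cV_v}_{\Gamma_1}-2\re\ev{\sP[A^{v\phi_v},D]}_{\Gamma_1}+\Big(\int v\phi_v^2\Big)\ev{\sP[D,D]}_{\Gamma_1}.
\]
By Lemma~\ref{lem:w}, $-2\Delta w=v\phi_v-U+u$ with $\|u\|_*\lesssim\fa^3\kH^{7/2}\le\omega^2$. The contribution of $u$ is bounded with \eqref{eq:Abound}. When we add the above identity to the one in Lemma~\ref{lem:kin}, the terms with $A^{v\phi_v}$ cancel, and we are left with
\begin{align*}
\ev{\cH_v}_{\Gamma_1}={}&\ev{\cK}_{\Gamma_0}+L^3Q+2\re\ev{\sP[A^U,D]}_{\Gamma_1}-\Big(\int2|\nabla w|^2+v\phi_v^2\Big)\ev{\sP[D,D]}_{\Gamma_1}\\
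&+L^3\cO\big(\omega\nu+\omega^2+\fa^{3/2}\kappa\big).
\end{align*}
We now apply Lemma~\ref{lem:int} and \eqref{eq:constant}. They show that the two terms containing $\sP$ add up to $\ev{\cW}_{\Gamma_0}+L^3\cO(\fa\omega+\omega\nu)$. Finally, $\nu\lesssim\kappa/\kH+\omega$ gives
\[
\omega\nu+\fa^{3/2}\kappa\lesssim\fa\kH^{-3/2}\kappa+\omega^2\lesssim\kH^{-2}\kappa^2+\fa^2\kH^{-1}.
\]
Since $\omega^2\le\fa\omega=\fa^2\kH^{-1/2}$, this proves \eqref{eq:identity}.\qed

\subsection{Proof of Proposition~\ref{prop:energy}}

In this subsection $\Gamma_0=G$, and $B$ is constructed from $\tilde v$.

\emph{Step 1: the soft potential.} Lemma~\ref{lem:coercive} gives $\kappa(G)^2\lesssim\fa^2\kH$. To bound $Q$, let $|r|\le2R$ and $x=-y=r/2$. From \eqref{eq:pair} and Lemmas~\ref{lem:flow} and \ref{lem:densities} we get
\begin{gather*}
\big\|[\psi_\tau(y)\psi_\sigma(x),B]+w(r)D_{\sigma\tau}(0)\big\|_{\Gamma_t}\lesssim\omega\kH^3,\\
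\|\alpha_t(D(0))-D(0)\|_G\lesssim\omega.
\end{gather*}
By Duhamel's formula, the norm in \eqref{eq:Q} is therefore at most
\[
\big\|\psi_\tau(y)\psi_\sigma(x)-(w+\phi_{\tilde v})(r)D_{\sigma\tau}(0)\big\|_G+\cO(\omega\kH^3).
\]
This is $\lesssim\fa\kH^C$. Indeed, $|w+\phi_{\tilde v}-1|\le C\fa\kH$ by Lemma~\ref{lem:w}, we have \eqref{eq:psib}, and $\|b_\tau(y)b_\sigma(x)-D_{\sigma\tau}(0)\|\lesssim|r|$. Since $\int\tilde v\le2g$, we conclude that $Q\lesssim\fa^3\kH^C$. Proposition~\ref{prop:identity} now yields
\begin{equation}\label{eq:softenergy}
\ev{\cH_{\tilde v}}_{\Gamma_1}\le\ev{\cK+\cW}_G+L^3\cO(\fa^2\kH^{-1/2}).
\end{equation}

\emph{Step 2: the deletion.} Let $\Psi$ be an $n$-particle eigenfunction of $\Gamma_1$. We abbreviate $v_{ik}=v(x_i-x_k)$. By \eqref{eq:factor} and $v\ge0$, the energy of the first marginal of $\cT\Psi$ is
\begin{equation}\label{eq:thin}
\sum_I\sum_{i\notin I}\int\Big(|\nabla_i(\vartheta_I\Psi)|^2+\frac12\sum_{k\notin I\cup\{i\}}v_{ik}|\vartheta_I\Psi|^2\Big)
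\le\sum_i\int\Big(|\nabla_i(\mathsf J_i\Psi)|^2+\frac12\sum_{k\ne i}v_{ik}|\mathsf J_i\Psi|^2\Big).
\end{equation}
Fix $i$, the spins and the points $x_k$ with $k\ne i$, and write $x=x_i$. For $u\in\{v,\tilde v\}$, let $\varphi_u=\min\{1,\phi_u/(1-\fa/2R)\}$. Then $\sj=\varphi_v/\varphi_{\tilde v}$. The scattering equation implies
\begin{equation}\label{eq:weak}
\int\Big(\nabla\varphi_u\cdot\nabla\zeta+\frac12u\varphi_u\zeta\Big)=c_R\int_{|x|=2R}\zeta\de S
\end{equation}
for all $\zeta\in H^1$ with $\int u|\zeta|^2<\infty$. The constant $c_R>0$ is the same for both potentials, because $\phi_v=\phi_{\tilde v}$ for $|x|\ge2R$.

Let $\varphi_{u,k}=\varphi_u(\cdot-x_k)$, $\Phi_u=\prod_k\varphi_{u,k}$ and $\Phi_u^{(k)}=\prod_{l\ne k}\varphi_{u,l}$. For a smooth function $\Theta$ we have $|\nabla(\Phi_u\Theta)|^2=\Phi_u^2|\nabla\Theta|^2+\nabla\Phi_u\cdot\nabla(\Phi_u|\Theta|^2)$. We apply \eqref{eq:weak}, centered at $x_k$, with $\zeta=\Phi_u^{(k)}\Phi_u|\Theta|^2$, and sum over $k$. This gives
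\begin{multline}\label{eq:gsr}
\int\Big(|\nabla(\Phi_u\Theta)|^2+\frac12\sum_ku(x-x_k)|\Phi_u\Theta|^2\Big)
=\int\Phi_u^2|\nabla\Theta|^2+c_R\sum_k\int_{|x-x_k|=2R}\Phi_u^2|\Theta|^2\de S\\
-\sum_{k\ne l}\int\nabla\varphi_{u,k}\cdot\nabla\varphi_{u,l}\,\Phi^{(k)}_u\Phi_u^{(l)}|\Theta|^2.
\end{multline}
Since $\Phi_v\le\Phi_{\tilde v}$, the first two terms on the r.h.s. are smaller for $u=v$ than for $u=\tilde v$. In the last term we use $\Phi_u^{(k)}\le2\Phi_{\tilde v}$ and, from \eqref{eq:newton}, $|\nabla\varphi_u|\le C\ell$ with $\ell(x)=|x|^{-1}\mathbf 1(|x|\le2R)$. We compare the two identities and let $\Theta$ tend to $\Psi/\Phi_{\tilde v}$ in $H^1$. The passage to the limit is justified by Hardy's inequality and Fatou's lemma. It follows that the r.h.s. of \eqref{eq:thin} is at most
\[
\ev{\Psi,\cH_{\tilde v}\Psi}+C\sum_{i,k,l\text{ distinct}}\int\ell(x_i-x_k)\,\ell(x_i-x_l)\,|\Psi|^2.
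\]
We sum over the eigenfunctions of $\Gamma_1$, weighted by its eigenvalues. By Lemma~\ref{lem:densities}, the last term contributes at most $CL^3M_3(1)^2\|\ell\|_1^2\lesssim L^3\fa^4\kH^9$. Together with \eqref{eq:softenergy}, this proves the proposition.\qed

\section{Bound for the entropy}\label{sec:entropy}

In \cite{BDS} each eigenfunction of the dressed state is normalized separately, and the entropy loss is controlled by their overlaps. In our construction the unitary part of the dressing costs no entropy. The remaining loss is at most the entropy of the deleted particles.

\begin{proposition}\label{prop:entropy}
The state $\Gamma$ in \eqref{eq:trial} satisfies
\[
S(\Gamma)\ge S(G)-L^3\cO(\fa^3\kH^C),\qquad0\le\rho_\sigma-L^{-3}\ev{\cN_\sigma}_\Gamma\lesssim\fa^3\kH^C.
\]
\end{proposition}

\begin{proof}
A particle is deleted only if another one is within the distance $2R$. Lemma~\ref{lem:densities} therefore gives
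\begin{equation}\label{eq:Ndel}
\ev{\cN}_{\Gamma^{\mathrm{del}}}\le CL^3R^3M_2(1)^2\lesssim L^3\fa^3\kH^6.
\end{equation}
This proves the second claim, since $\ev{\cN_\sigma}_\Gamma+\ev{\cN_\sigma}_{\Gamma^{\mathrm{del}}}=\rho_\sigma L^3$.

We also need a rough bound for the kinetic energy of $\Gamma^{\mathrm{del}}$. Write $\sj_{ik}=\sj(x_i-x_k)$ and consider the unit vector $\bigotimes_{i<k}\big(\sj_{ik},(1-\sj_{ik}^2)^{1/2}\big)$, whose entries are labeled by graphs. The numbers $\vartheta_I$ are the norms of its projections onto mutually orthogonal coordinate subspaces. Each factor of the tensor product is orthogonal to its own derivative. With Lemma~\ref{lem:soft} we thus obtain
\[
\sum_I|\nabla_i\vartheta_I|^2\le\sum_{k\ne i}\Big(|\nabla_i\sj_{ik}|^2+\big|\nabla_i(1-\sj_{ik}^2)^{1/2}\big|^2\Big)\le C\sum_{k\ne i}\ell(x_i-x_k)^2.
\]
The IMS formula, \eqref{eq:softenergy} and Lemma~\ref{lem:densities} now show that
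\[
\ev{\cK}_{\Gamma^{\mathrm{del}}}\le\ev{\cK}_{\Gamma_1}+CL^3RM_2(1)^2\lesssim L^3\kH^C.
\]
Here we used $\ev{\cK+\cW}_G\lesssim L^3\kH^C$, which follows from Lemma~\ref{lem:local}(a) and the product structure of $G$.

We apply the Gibbs variational principle to the one-body operator $\fa^4\cK+9|\ln\fa|\,\cN$. Together with \eqref{eq:Ndel} it gives
\[
S(\Gamma^{\mathrm{del}})\le\fa^4\ev{\cK}_{\Gamma^{\mathrm{del}}}+9|\ln\fa|\,\ev{\cN}_{\Gamma^{\mathrm{del}}}+q\,\fa^9\sum_{p\in\Lambda^*}e^{-\fa^4p^2}\lesssim L^3\fa^3\kH^C.
\]
Since $\cT e^B$ is an isometry, subadditivity of the entropy yields $S(G)\le S(\Gamma)+S(\Gamma^{\mathrm{del}})$.
\end{proof}

\section{The free energy of the effective Hamiltonian}\label{sec:eff}

\begin{proposition}\label{prop:eff}
If $\dH$ is small enough, then
\[
L^{-3}F_\eff=f_0(T)+g\sum_{\sigma<\tau}\rho_\sigma\rho_\tau+\fa^2f_2(T)+\cO(\fa^2\kH^{-1}).
\]
\end{proposition}

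The free energy of $\cK+s\cW$ at fixed densities is a concave function of $s$, and $\ev{\cW}_{G_s}$ is a supergradient. Its value at $s=0$, divided by $L^3$, tends to $f_0(T)$. Hence
\begin{equation}\label{eq:coupling}
L^{-3}F_\eff=f_0(T)+L^{-3}\int_0^1\ev{\cW}_{G_s}\de s+o(1)\qquad(L\to\infty),
\end{equation}
and it suffices to compute $\ev{\cW}_{G_s}$. We fix $s$ and denote by $G^0_s$ the Gibbs state of $\cK-\sum_\sigma\mu_\sigma(s)\cN_\sigma$. The associated scalar product and generator are $(\cdot,\cdot)_0$ and $\cL_0$. We begin with an approximate Wick theorem that is uniform in the temperature.

\begin{lemma}\label{lem:wick}
Every local polynomial $Z$ satisfies $|\ev{Z(0)}_{G_s}-\ev{Z(0)}_{G^0_s}|\lesssim\fa^{1/2}\kH^C|Z|$.
\end{lemma}

\begin{proof}
Consider the operators $a[u]=L^{-3/2}\sum_{|p|\le6\kH}u_pa_{p,\sigma}$ with $|u_p|\le1$ and arbitrary $\sigma$. They have norm at most $C\kH^{3/2}$ and include the $c_\sigma(x)$. We prove the bound for products of such operators and their adjoints, by induction on the number of factors. Odd products have expectation zero in both states.

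Let $X$ be an odd product, and let $(nu)_p=n(\epsilon_{p\sigma})u_p$. By \eqref{eq:KMS} and \eqref{eq:xi},
\[
\ev{Xa[u]}_{G_s}=\ev{\{X,a[nu]\}}_{G_s}+\Big(X^*,L^{-3/2}\sum_pu_p\xi_{p\sigma}\Big).
\]
The $\xi_{p\sigma}$ are mutually orthogonal by translation invariance, and $\|\xi_{p\sigma}\|_+\le1$. By \eqref{eq:occ1}, the last term is therefore $\lesssim\fa^{1/2}\kH^C\|X\|$. The same identity holds in $G^0_s$ without the last term. The anticommutator is a linear combination of shorter products with coefficients at most $C\kH^3$, so the induction hypothesis applies to it. Products that end with a creation operator are reduced to this case by $\ev{Xa[u]^*}=\ev{\{X,a[u]^*\}}-\overline{\ev{X^*a[u]}}$.
\end{proof}

Explicitly, with $p_3=p$ and $p_4=p_1+p_2-p_3$,
\[
J_{p\sigma}=L^{-3}\sum_{\tau\ne\sigma}\sum_{p_1,p_2}\sw\;a^*_{p_4,\tau}a_{p_2,\tau}a_{p_1,\sigma}.
\]
We remove the component along $a_{p,\sigma}$ and set $\tilde J_{p\sigma}=J_{p\sigma}-\lambda_{p\sigma}a_{p,\sigma}$, where
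\begin{equation}\label{eq:lambda}
\lambda_{p\sigma}=(a_{p,\sigma},J_{p\sigma})=L^{-3}\sum_{\tau\ne\sigma}\sum_k\sw(p,k;p,k)\,\ev{a^*_{k,\tau}a_{k,\tau}}_{G_s}.
\end{equation}
Note that $|\lambda_{p\sigma}|\le C\fa$. In what follows, $p_1,p_3$ carry the spin $\sigma$ and $p_2,p_4$ the spin $\tau$. We write $\epsilon_i$ for the corresponding energies, $\mathsf n_i=n(\epsilon_i)$ and $\bar{\mathsf n}_i=1-\mathsf n_i$, and we define
\begin{equation}\label{eq:Omega}
\Omega=p_3^2+p_4^2-p_1^2-p_2^2=2(p_3-p_1)\cdot(p_3-p_2),\qquad E=\epsilon_1+\epsilon_2-\epsilon_4=\epsilon_3-\Omega.
\end{equation}

\begin{lemma}\label{lem:spectral}
There is an absolute constant $N$ such that, for $p\in P_\rW$ and $\varphi\in H^N(\R)$, both $(J_{p\sigma},\varphi(\cL)\tilde J_{p\sigma})$ and $(\tilde J_{p\sigma},\varphi(\cL)\tilde J_{p\sigma})$ are equal to
\begin{equation}\label{eq:spectral}
L^{-6}\sum_{\tau\ne\sigma}\sum_{p_1,p_2}\sw^2\big(\mathsf n_1\mathsf n_2\bar{\mathsf n}_4+\bar{\mathsf n}_1\bar{\mathsf n}_2\mathsf n_4\big)\varphi(E)+\cO\big(\fa^{5/2}\kH^C\|\varphi\|_{H^N}\big).
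\end{equation}
\end{lemma}

\begin{proof}
Let $X,Y$ be local polynomials of degree one or three. Duhamel's formula reads
\[
e^{\ii t\cL}Y_p-e^{\ii t\cL_0}Y_p=\ii s\int_0^te^{\ii(t-t')\cL}\big[e^{\ii t'\cL_0}Y_p,\cW\big]\de t'.
\]
Since $e^{\ii t\cL}$ is unitary, Lemma~\ref{lem:local} shows that the $\|\cdot\|_+$-norm of this difference is $\lesssim\fa(\kH\ev t)^C|Y|$. By the same lemma, $(X_p,e^{\ii t\cL_0}Y_p)$ is the expectation of a local polynomial of size $\lesssim(\kH\ev t)^C|X||Y|$, to which we apply Lemma~\ref{lem:wick}. Hence
\begin{equation}\label{eq:compare}
\big|(X_p,e^{\ii t\cL}Y_p)-(X_p,e^{\ii t\cL_0}Y_p)_0\big|\lesssim\fa^{1/2}(\kH\ev t)^C|X||Y|.
\end{equation}
We write $\varphi$ as a Fourier integral and use $\int|\hat\varphi(t)|\ev t^C\de t\le C\|\varphi\|_{H^N}$ for $N\ge C+1$. This allows us to replace $(\cdot,\cdot)$ and $\cL$ by $(\cdot,\cdot)_0$ and $\cL_0$ in both quantities, with the stated error.

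Let $\lambda^0_{p\sigma}=(a_{p,\sigma},J_{p\sigma})_0$. By \eqref{eq:compare} at $t=0$ we have $|\lambda_{p\sigma}-\lambda^0_{p\sigma}|\lesssim\fa^{3/2}\kH^C$. We may thus also replace $\tilde J_{p\sigma}$ by $J^0=J_{p\sigma}-\lambda^0_{p\sigma}a_{p,\sigma}$. As $a_{p,\sigma}$ is an eigenvector of $\cL_0$ that is orthogonal to $J^0$, both quantities become $(J^0,\varphi(\cL_0)J^0)_0$. By Wick's theorem for $G_s^0$, this is the sum in \eqref{eq:spectral}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eff}]
We have $\cW=\frac12\sum_{p,\sigma}a^*_{p,\sigma}J_{p\sigma}$. From \eqref{eq:KMS} and $(a_{p,\sigma},\tilde J_{p\sigma})=0$ we obtain the exact formula
\begin{equation}\label{eq:GM}
\ev{\cW}_{G_s}=\frac12\sum_{p,\sigma}\lambda_{p\sigma}\ev{a^*_{p,\sigma}a_{p,\sigma}}_{G_s}+\frac12\sum_{p\in P_\rW,\,\sigma}(\xi_{p\sigma},\tilde J_{p\sigma}).
\end{equation}
By \eqref{eq:lambda}, \eqref{eq:wlow} and \eqref{eq:occ2}, the first sum on the r.h.s. contributes
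\begin{equation}\label{eq:hartree}
L^3\Big[(g+g^2\iota_2)\sum_{\sigma<\tau}\rho_\sigma\rho_\tau+\cO(\fa^3\kH^C)\Big].
\end{equation}
For the second sum we introduce a parameter $\eta\in(\fa,1)$ and the error
\[
\mathcal E=\fa^2\big(\kH^{-1}+\eta^{1/2}\kH^C+\fa^{1/4}(\kH/\eta)^C\big).
\]
Let $\zeta(E)$ be the value of $\theta$ at radius $|E|/\eta$, and let $\varphi_\epsilon=(1-\zeta)\gamma_\epsilon$. By \eqref{eq:xi},
\begin{equation}\label{eq:split}
(\xi_{p\sigma},\tilde J_{p\sigma})=(\xi_{p\sigma},\zeta(\cL)\tilde J_{p\sigma})+s\,(J_{p\sigma},\varphi_{\epsilon_{p\sigma}}(\cL)\tilde J_{p\sigma}).
\end{equation}
For fixed $T$ and $\eta$, the momentum sums that arise from \eqref{eq:spectral} converge to integrals as $L\to\infty$, uniformly in the chemical potentials. We will use the following consequence of \eqref{eq:Omega}. For fixed $|p_3|\le3\kH$ and any interval $\mathcal I$,
\begin{equation}\label{eq:density}
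\big|\{(p_1,p_2)\mid|p_1|,|p_2|\le3\kH,\ \Omega\in\mathcal I\}\big|\le C\kH^2|\mathcal I|\int_{|p_1|\le3\kH}\frac{\de p_1}{|p_3-p_1|}\le C\kH^4|\mathcal I|.
\end{equation}

\emph{Step 1: small energies.} Lemma~\ref{lem:spectral} with $\varphi=\zeta^2$ and \eqref{eq:density} give
\[
\|\zeta(\cL)\tilde J_{p\sigma}\|_+^2\lesssim\fa^2\eta\kH^4+\fa^{5/2}(\kH/\eta)^C.
\]
By \eqref{eq:occ1}, the first term on the r.h.s. of \eqref{eq:split} therefore contributes $L^3\cO(\mathcal E)$ to \eqref{eq:GM}.

\emph{Step 2: the remaining energies.} By \eqref{eq:gamma} we have $\|\varphi_\epsilon\|_{H^N}\le C\eta^{-N-1}$, uniformly in $\epsilon$ and $T$. We can thus apply Lemma~\ref{lem:spectral} to the last term in \eqref{eq:split}. The identity $\bar{\mathsf n}_1\bar{\mathsf n}_2\mathsf n_4=e^{E/T}\mathsf n_1\mathsf n_2\bar{\mathsf n}_4$ implies
\[
\big(\mathsf n_1\mathsf n_2\bar{\mathsf n}_4+\bar{\mathsf n}_1\bar{\mathsf n}_2\mathsf n_4\big)\gamma_{\epsilon_3}(E)=-\frac\Pi\Omega,\qquad
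\Pi=\mathsf n_1\mathsf n_2(1-\mathsf n_3-\mathsf n_4)-\mathsf n_3\mathsf n_4(1-\mathsf n_1-\mathsf n_2).
\]
Up to $\cO(\mathcal E)$, the contribution of the last term in \eqref{eq:split} to $L^{-3}\ev\cW_{G_s}$ is hence
\begin{equation}\label{eq:second}
-s\sum_{\sigma<\tau}\int\sw^2\,(1-\zeta(E))\,\frac\Pi\Omega\db p_1\db p_2\db p_3.
\end{equation}
Here and in the next sentence it is immaterial which spin of a pair is called $\sigma$: the sum is to be read as one half of the sum over $\sigma\ne\tau$. We claim that $(1-\zeta(E))/\Omega$ can be replaced by $\Omega/(\Omega^2+\eta^2)$ with an error $\cO(\mathcal E)$. Indeed, \eqref{eq:gamma} shows that $|\Pi/\Omega|$ is bounded by a constant times each of $|\epsilon_3E|^{-1/2}$ and $|\epsilon_3\Omega|^{-1/2}$. We also have $\int_{|p_3|\le3\kH}|\epsilon_3|^{-1/2}\de p_3\le C\kH^2$. With \eqref{eq:density} it follows that
\[
\int\sw^2\Big(\zeta(E)+\frac{\eta^2}{\Omega^2+\eta^2}\Big)\Big|\frac\Pi\Omega\Big|\db p_1\db p_2\db p_3\le C\fa^2\eta^{1/2}\kH^6.
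\]
The new kernel is bounded by $1/\eta$. By \eqref{eq:occ1}, we may therefore replace the $\mathsf n_i$ by the distributions $n_\sigma,n_\tau$ of the ideal gas, at the cost $\cO(\fa^3\kH^C/\eta)$. The kernel is odd under $(p_1,p_2)\leftrightarrow(p_3,p_4)$, so the two parts of $\Pi$ contribute equally. Thus \eqref{eq:second} equals
\begin{equation}\label{eq:second2}
-2s\sum_{\sigma<\tau}\int\sw^2\,n_\sigma(p_1)n_\tau(p_2)\big(1-n_\sigma(p_3)-n_\tau(p_4)\big)\frac{\Omega}{\Omega^2+\eta^2}\db p_1\db p_2\db p_3+\cO(\mathcal E).
\end{equation}

\emph{Step 3: removal of the cutoffs.} Since $n_\sigma(p)\le Ce^{-cp^2}$, we can restrict the argument of each distribution to $|p|\le\kL/3$, and later remove this restriction, with an error smaller than any power of $\fa$.

In the terms that are cubic in the distributions, all four momenta are then at most $\kL$, and $\sw=g+\cO(\fa^2\kH)$. By Lemma~\ref{lem:I}, these terms contribute $2s\fa^2f_2(T)+\cO(\mathcal E)$.

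In the quadratic term we set $k=(p_3-p_4)/2$ and $k_0=(p_1-p_2)/2$. By \eqref{eq:wlow}, $\sw=g\,\theta(k/\kH)+\cO(\fa^2\kH)$. Moreover, $\Omega/(\Omega^2+\eta^2)=\re(2k^2-z)^{-1}$ with $z=2k_0^2+\ii\eta$. We have
\[
\int\Big(\frac1{2k^2-z}-\frac1{2k^2}\Big)\db k=-\frac{\sqrt{-z/2}}{8\pi},
\]
and the real part of this number is $O(\eta^{1/2})$. The modulus of the integrand has an integral $\lesssim\kH^{-1}$ over $|k|\ge\kH$. Consequently,
\[
\int\theta(k/\kH)^2\frac\Omega{\Omega^2+\eta^2}\db k=\iota_2+\cO(\eta^{1/2}+\kH^{-1}),
\]
and the quadratic term contributes $-2sg^2\iota_2\sum_{\sigma<\tau}\rho_\sigma\rho_\tau+\cO(\mathcal E)$ to \eqref{eq:second2}.

Together with \eqref{eq:hartree}, we have shown that
\[
L^{-3}\ev\cW_{G_s}=\big(g+(1-2s)g^2\iota_2\big)\sum_{\sigma<\tau}\rho_\sigma\rho_\tau+2s\fa^2f_2(T)+\cO(\mathcal E),
\]
uniformly in $s$. The term with $\iota_2$ vanishes upon integration over $s$ in \eqref{eq:coupling}. With the exponent $C$ from the definition of $\mathcal E$, we now choose $\eta=\kH^{-2C-2}$, and then $\dH$ so small that $\eta>\fa$ and $\fa^{1/4}(\kH/\eta)^C\le\kH^{-1}$. Then $\mathcal E\le3\fa^2\kH^{-1}$, and the proposition follows.
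\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first let $T>0$ and compare $F(T,L)$ with $F_\eff$.

\emph{Upper bound.} By Propositions~\ref{prop:energy} and \ref{prop:entropy}, the trial state satisfies
\[
\cF(\Gamma)\le F_\eff+L^3\cO(\fa^2\kH^{-1/2}).
\]
Its densities $\rho'_\sigma\le\rho_\sigma$ satisfy $t:=\max_\sigma(\rho_\sigma-\rho'_\sigma)\lesssim\fa^3\kH^C$. If $t>0$, we correct them by mixing $\Gamma$ with a crude state. Place at least $q(2L^3+1)$ balls of a fixed small radius in $\Lambda$, at mutual distances larger than $R_0$. Consider states in which each ball is either empty or contains one particle in its Dirichlet ground state. Their convex combinations realize all densities in $[0,2]^q$, with energy at most $CL^3$. Let $\Gamma^\circ$ be such a state with the densities $\rho'_\sigma+(\rho_\sigma-\rho'_\sigma)/t$. Then $(1-t)\Gamma+t\Gamma^\circ$ has the densities $\rho_\sigma$. The functional $\cF$ is convex and bounded from below by $-CL^3$. Therefore
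\begin{equation}\label{eq:upper}
F(T,L)\le\cF(\Gamma)+CtL^3\le F_\eff+L^3\cO(\fa^2\kH^{-1/2}).
\end{equation}

\emph{Lower bound.} Assume first that $v$ is bounded, and construct $B$ from $v$. Let $\Gamma_1$ be the minimizer in \eqref{eq:F} and $\Gamma_0=e^{-B}\Gamma_1e^B$. Both states are admissible and have the same entropy. We apply Proposition~\ref{prop:identity} and drop $Q\ge0$. Then we use Lemma~\ref{lem:coercive} to bound $\kappa(\Gamma_0)$. This gives
\[
F(T,L)-F_\eff\ge\big(1-\cO(\kH^{-2})\big)\big(\cF_\eff(\Gamma_0)-F_\eff\big)-L^3\cO(\fa^2\kH^{-1/2}).
\]
The first term on the r.h.s. is nonnegative for small $\fa$. With Proposition~\ref{prop:eff} we conclude that
\begin{equation}\label{eq:lower}
\liminf_{L\to\infty}L^{-3}F(T,L)\ge f_0(T)+8\pi\fa\sum_{\sigma<\tau}\rho_\sigma\rho_\tau+\fa^2f_2(T)-C\fa^{2+\dH/4}.
\end{equation}
For general $v$ we apply \eqref{eq:lower} to $\min\{v,n\}\le v$ and let $n\to\infty$. The scattering lengths converge to $\fa$ (Appendix~\ref{app:scatt}), and the constant does not depend on $n$. Hence \eqref{eq:lower} holds for $v$ as well.

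Eqs.~\eqref{eq:upper}, \eqref{eq:lower} and Proposition~\ref{prop:eff} prove \eqref{eq:main} for $T>0$ and $\rho=1$, with $\delta=\dH/12$. To include $T=0$, note that every state satisfies $S(\Gamma')\le\ev\cK_{\Gamma'}+CL^3$. For $T<1$ this gives
\[
(1-T)F(0,L)-CTL^3\le F(T,L)\le F(0,L)\le CL^3.
\]
We can therefore let $T\to0$ after $L\to\infty$. Undoing the scaling completes the proof of Theorem~\ref{thm:main}.

Proposition~\ref{prop:lowT} is proved in Appendix~\ref{app:f2}. To obtain Corollary~\ref{cor:mass}, we subtract \eqref{eq:main} at temperature zero from \eqref{eq:main} at temperature $T$. The first order terms cancel, and \eqref{eq:lowT} gives
\[
f(T)-f(0)=f_0(T)-f_0(0)-\frac{q(q-1)(7\ln2-1)}{45\pi^2}\,\fa^2\kF^3T^2(1+o(1))+O\big(\fa^2\kF^7(\rho\fa^3)^\delta\big).
\]
In the limit considered, the last term is $o(\fa^2\kF^3T^2)$. Division by \eqref{eq:sommerfeld} yields \eqref{eq:mass}.\qed

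\appendix

\section{The scattering equation}\label{app:scatt}

The scattering length is defined by
\begin{equation}\label{eq:scatt}
8\pi\fa=\inf\Big\{\int_{\R^3}2|\nabla\phi|^2+v|\phi|^2\ \Big|\ 1-\phi\in\dot H^1(\R^3)\Big\}.
\end{equation}
We recall the following facts from \cite[Appendix~C]{LSSY}. There is a unique minimizer $\phi_v$. It is radial and nondecreasing, takes values in $[0,1]$, and equals $1-\fa/|x|$ for $|x|\ge R_0$. In particular, $\fa\le R_0$. It satisfies $\int(2\nabla\phi_v\cdot\nabla\zeta+v\phi_v\zeta)=0$ for compactly supported $\zeta\in H^1$ with $\int v|\zeta|^2<\infty$. Moreover, $m=2\Delta\phi_v$ is a nonnegative measure of mass $g=8\pi\fa$, supported in $\{|x|\le R_0\}$. For bounded $v$ we have $m=v\phi_v$.

Since $1-\phi_v=m*(8\pi|\cdot|)^{-1}$, Newton's theorem gives
\begin{equation}\label{eq:newton}
1-\phi_v(x)\le\min\Big\{1,\frac\fa{|x|}\Big\},\qquad|\nabla\phi_v(x)|=\frac{m(\{|y|\le|x|\})}{8\pi|x|^2}\le\min\Big\{\frac1{|x|},\frac\fa{|x|^2}\Big\}.
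\end{equation}
If $v_n$ increases pointwise to $v$, the scattering lengths converge. To see this, one takes a weak limit of the minimizers in \eqref{eq:scatt} and applies Fatou's lemma.

\begin{lemma}\label{lem:w}
Let $v$ be bounded, and let $w$ be defined by \eqref{eq:w}. Then $|1-\phi_v-w|\le C\fa\kH$. For every $N$,
\begin{equation}\label{eq:wpoint}
|w(x)|+|x|\,|\nabla w(x)|\le C_N\min\{1,\fa/|x|\}\,(1+\kH|x|)^{-N}.
\end{equation}
In particular, $\|w\|_*\lesssim\omega$, $\|\nabla w\|_*\lesssim\fa^{1/2}$ and $\int\ev x^4(|w|+|\nabla w|)\de x\lesssim\fa$. Moreover, $\|U\|_*\lesssim\fa\kH^{3/2}$, $\|2\Delta w+v\phi_v-U\|_*\lesssim\fa^3\kH^{7/2}$ and
\begin{equation}\label{eq:constant}
\int\big(2|\nabla w|^2+v\phi_v^2+2Uw\big)=g-g^2\iota_2+O(\fa^4\kH^3).
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of $1-\phi_v-w$ is $\hat m(k)\theta(k/\kH)/(2k^2)$, and $|\hat m|\le g$. This function is thus bounded by $C\fa\kH$, and its gradient by $C\fa\kH^2$. Together with \eqref{eq:newton}, this proves \eqref{eq:wpoint} for $|x|\le2/\kH$. For $|x|\ge2/\kH\ge2R_0$ we write $w=m*\kH K(\kH\,\cdot)$ with $\hat K(k)=(1-\theta(k))/(2k^2)$. The function $K$ is smooth away from the origin and decays rapidly together with its derivatives, which proves \eqref{eq:wpoint} in this region. The three norm bounds for $w$ follow by integration, and the one for $U$ by scaling.

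Next, $2\Delta w+m-U=g^{-1}m*U-U$. The probability measure $m/g$ is radial and supported in $\{|x|\le R_0\}$. A second order Taylor expansion bounds the $\|\cdot\|_*$-norm of the r.h.s. by $CR_0^2\|\nabla^2U\|_*\lesssim\fa^3\kH^{7/2}$.

Finally, $\hat m(k)=g(1+O(\fa^2k^2))$. By Plancherel's theorem, up to errors $O(\fa^4\kH^3)$,
\[
2\|\nabla w\|_2^2-2\|\nabla\phi_v\|_2^2=g^2(\iota_2-2\iota_1),\qquad\int Uw=g^2(\iota_1-\iota_2).
\]
Since $\int(2|\nabla\phi_v|^2+v\phi_v^2)=g$, this gives \eqref{eq:constant}.
\end{proof}

\begin{lemma}\label{lem:soft}
Let $v$ be as in Theorem~\ref{thm:main} and $R=2R_0$. There is a positive multiple $\tilde v$ of $\mathbf 1(R\le|x|\le2R)$ with scattering length $\fa$. It satisfies $\phi_{\tilde v}\ge1/2$ and $\int\tilde v\le2g$. The function $\sj=\phi_v/\phi_{\tilde v}$ takes values in $[0,1]$, equals $1$ for $|x|\ge2R$, and satisfies
\[
|\nabla\sj(x)|+\big|\nabla(1-\sj(x)^2)^{1/2}\big|\le C|x|^{-1}\mathbf 1(|x|\le2R).
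\]
\end{lemma}

\begin{proof}
The scattering length of $\lambda\mathbf 1(R\le|x|\le2R)$ is concave in $\lambda>0$, and hence continuous. It tends to $0$ as $\lambda\to0$ and to $2R>\fa$ as $\lambda\to\infty$. This gives $\tilde v$. The function $\phi_{\tilde v}$ is constant for $|x|\le R$, so \eqref{eq:newton} implies $\phi_{\tilde v}\ge1-\fa/R\ge1/2$. Consequently, $\int\tilde v\le2\int\tilde v\phi_{\tilde v}=2g$.

The two scattering solutions agree for $r=|x|\ge2R$. For $R\le r\le2R$,
\[
(\phi_v-\phi_{\tilde v})'(r)=\frac1{8\pi r^2}\int_{|y|>r}\tilde v\phi_{\tilde v}.
\]
Since $R$ and $\fa$ are comparable, this is comparable to $(2R-r)/R^2$. In this region, $1-\sj$ is therefore comparable to $(2R-r)^2/R^2$, and $|\sj'|\le C(2R-r)/R^2$. For $r\le R$ we have $\sj(r)\le\sj(R)\le1-c$, and $|\sj'|\le2/r$ by \eqref{eq:newton}. These bounds imply the claim.
\end{proof}

\section{Properties of the second order coefficient}\label{app:f2}

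The first lemma identifies the integral that appears in Section~\ref{sec:eff}. We will use that
\begin{equation}\label{eq:logistic}
n_\sigma(p)=\mathbb P(\mathsf e>p^2),\qquad h_\sigma(x)=\mathbb E\,[\mathsf e-x]_+^{1/2},
\end{equation}
where the random variable $\mathsf e$ has the density $-n'(\cdot-\mu^0_\sigma)$. It has mean $\mu_\sigma^0$, variance $\pi^2T^2/3$ and exponential tails on the scale $T$.

\begin{lemma}\label{lem:I}
Let $\rho=1$, $0<T\le T_0$ and $0<\eta<1$, and let $\Omega$ be as in \eqref{eq:Omega}. Then
\begin{multline*}
\int n_\sigma(p_1)n_\tau(p_2)n_\sigma(p_3)\frac{\Omega}{\Omega^2+\eta^2}\db p_1\db p_2\db p_3\\
=\frac1{64\pi^6}\int_0^\infty\!\!\int_0^\infty h_\sigma(x)h_\tau(y)h_\sigma(x+y)\de x\de y+O(\eta^{1/2}),
\end{multline*}
uniformly in $T$ and in the spin densities.
\end{lemma}

\begin{proof}
The l.h.s. equals $\int_0^\infty e^{-\eta s}I(s)\de s$, where $I(s)$ is the same integral with $\sin(s\Omega)$ in place of the fraction. By \eqref{eq:logistic}, $n_\tau$ is an average of indicator functions of balls. Hence $|\hat n_\tau(y)|\le C\ev y^{-2}$, uniformly in $T$. We integrate over $p_2$ first and find
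\[
|I(s)|\le C\int n_\sigma(p_1)n_\sigma(p_3)\ev{s(p_3-p_1)}^{-2}\de p_1\de p_3\le C\ev s^{-2}.
\]
The l.h.s. is therefore $\int_0^\infty I(s)\de s+O(\eta^{1/2})$. The same estimate shows that $\int_0^\infty I(s)\de s$ is a continuous trilinear form in the three distributions, viewed as Schwartz functions.

We evaluate this form for the Gaussians $e^{-t_jp_j^2}$, $j=1,2,3$. The quadratic form $\sum_jt_jp_j^2-\ii s\Omega$ has, in each Cartesian component, the determinant
\[
t_1t_2t_3-2\ii s\,t_1t_2+s^2(t_1+t_2+t_3).
\]
With $\int_0^\infty(A+2Bs+Cs^2)^{-3/2}\de s=A^{-1/2}(B+\sqrt{AC})^{-1}$ we obtain
\[
\int_0^\infty I(s)\de s=\frac{(4\pi)^{-9/2}}{\sqrt{t_1t_2t_3}\,(t_1+t_3)(t_2+t_3)}.
\]
The functions that correspond to $h_\sigma$ are $h_j(x)=\int_0^\infty e^{-t_j(k^2+x)}\de k=\frac12(\pi/t_j)^{1/2}e^{-t_jx}$. The above expression equals $(64\pi^6)^{-1}\iint h_1(x)h_2(y)h_3(x+y)\de x\de y$, as claimed.

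For fugacities $|z_\sigma|<1$, the series $z_\sigma/(z_\sigma+e^{p^2/T})=-\sum_{r\ge1}(-z_\sigma)^re^{-rp^2/T}$ converges in Schwartz space, and the identity follows by linearity. Both sides are holomorphic in $z_\sigma,z_\tau\in\mathbb C\setminus(-\infty,-1]$. The identity therefore holds for all positive fugacities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lowT}]
By scaling we assume $\kF=1$. Let $r(x)=[x]_+^{1/2}$ and
\[
\sG(e_1,e_2,e_3)=\int_0^\infty\!\!\int_0^\infty r(e_1-x)\,r(e_2-y)\,r(e_3-x-y)\de x\de y.
\]
By \eqref{eq:logistic}, $f_2(T)=q(q-1)\pi^{-4}\,\mathbb E\,\sG(\mathsf e_1,\mathsf e_2,\mathsf e_3)$ with independent copies $\mathsf e_i$ of $\mathsf e$. The density constraint reads $\mathbb E[\mathsf e]_+^{3/2}=1$, which gives $\mu^0_\sigma=1-\pi^2T^2/12+o(T^2)$.

We denote partial derivatives of $\sG$ by subscripts. The first derivatives and the mixed second derivatives are continuous. Indeed, $r'$ is locally integrable, and any two of the three arguments of $r$ are independent linear functions of $(x,y)$. An integration in $x$ shows
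\begin{equation}\label{eq:G13}
\sG_1+\sG_3=r(e_1)\int_0^\infty r(e_2-y)\,r(e_3-y)\de y,
\end{equation}
and the same holds with the indices $1$ and $2$ exchanged. The r.h.s. is continuously differentiable on $(0,\infty)^3$, so $\sG$ is of class $C^2$ there. It is also polynomially bounded and homogeneous of degree $7/2$. A Taylor expansion at $(1,1,1)$ thus gives
\begin{equation}\label{eq:taylor}
\mathbb E\,\sG=\sG+\pi^2T^2\Big(-\frac7{24}\sG+\frac16(\sG_{11}+\sG_{22}+\sG_{33})\Big)+o(T^2),
\end{equation}
where $\sG$ and its derivatives are from now on evaluated at $(1,1,1)$.

With the substitution $u=\sqrt{1-y}$ we compute
\[
\sG_{13}=\sG_{23}=\frac12\int_0^1u^2\ln\frac{1+u}{1-u}\de u=\frac{1+2\ln2}6.
\]
From \eqref{eq:G13} we read off $\sG_1+\sG_3=\frac12$, $\sG_{11}+\sG_{13}=\frac14$ and $\sG_{13}+\sG_{33}=\frac12$. By symmetry, $\sG_2=\sG_1$ and $\sG_{22}=\sG_{11}$. Euler's relations for homogeneous functions read $2\sG_1+\sG_3=\frac72\sG$ and $2\sG_{13}+\sG_{33}=\frac52\sG_3$. Solving these linear equations, we find
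\[
\sG=\frac4{35}(2-\sG_{13})=\frac{2(11-2\ln2)}{105},\qquad\sG_{11}+\sG_{22}+\sG_{33}=1-3\sG_{13}=\frac12-\ln2.
\]
The bracket in \eqref{eq:taylor} therefore equals $-(7\ln2-1)/45$, which proves \eqref{eq:lowT}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A.~A.~Abrikosov, I.~M.~Khalatnikov, \emph{Concerning a model for a non-ideal Fermi gas}, Sov. Phys. JETP \textbf{6}, 888 (1958).
\bibitem{BBCD} G.~Basti, C.~Boccato, S.~Cenatiempo, A.~Deuchert, \emph{A new upper bound on the specific free energy of dilute Bose gases}, arXiv:2507.20877.
\bibitem{BBCOS} G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati, B.~Schlein, \emph{The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound}, arXiv:2603.13084.
\bibitem{BCOPS} G.~Basti, S.~Cenatiempo, A.~Olgiati, G.~Pasqualetti, B.~Schlein, \emph{A second order upper bound for the ground state energy of a hard-sphere gas in the Gross--Pitaevskii regime}, Commun. Math. Phys. \textbf{399} (2023).
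\bibitem{BDS} C.~Boccato, A.~Deuchert, D.~Stocker, \emph{Upper bound for the grand canonical free energy of the Bose gas in the Gross--Pitaevskii limit}, SIAM J. Math. Anal. \textbf{56} (2024).
\bibitem{Bro} M.~Brooks, \emph{Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond}, Commun. Math. Phys. \textbf{406} (2025).
\bibitem{CD} M.~Caporaletti, A.~Deuchert, \emph{Upper bound for the grand canonical free energy of the Bose gas in the Gross--Pitaevskii limit for general interaction potentials}, Ann. Henri Poincar\'e (2024).
\bibitem{CWZ} X.~Chen, J.~Wu, Z.~Zhang, \emph{The second order Huang--Yang approximation to the Fermi thermodynamic pressure}, arXiv:2505.23136.
\bibitem{FGHP} M.~Falconi, E.~L.~Giacomelli, C.~Hainzl, M.~Porta, \emph{The dilute Fermi gas via Bogoliubov theory}, Ann. Henri Poincar\'e \textbf{22} (2021).
\bibitem{FGJMO} S.~Fournais, T.~Girardot, L.~Junge, L.~Morin, M.~Olivieri, \emph{The ground state energy of a two-dimensional Bose gas}, Commun. Math. Phys. \textbf{405} (2024).
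\bibitem{FS} S.~Fournais, J.~P.~Solovej, \emph{The energy of dilute Bose gases}, Ann. of Math. \textbf{192} (2020).
\bibitem{Gal} V.~M.~Galitskii, \emph{The energy spectrum of a non-ideal Fermi gas}, Sov. Phys. JETP \textbf{7}, 104 (1958).
\bibitem{GM} V.~M.~Galitskii, A.~B.~Migdal, \emph{Application of quantum field theory methods to the many body problem}, Sov. Phys. JETP \textbf{7}, 96 (1958).
\bibitem{Gia} E.~L.~Giacomelli, \emph{An optimal upper bound for the dilute Fermi gas in three dimensions}, J. Funct. Anal. \textbf{285} (2023).
\bibitem{GHNS1} E.~L.~Giacomelli, C.~Hainzl, P.~T.~Nam, R.~Seiringer, \emph{The Huang--Yang formula for the low-density Fermi gas: upper bound}, arXiv:2409.17914.
\bibitem{GHNS2} E.~L.~Giacomelli, C.~Hainzl, P.~T.~Nam, R.~Seiringer, \emph{The Huang--Yang conjecture for the low-density Fermi gas}, arXiv:2505.22340.
\bibitem{Gin} J.~Ginibre, \emph{Reduced density matrices of quantum gases. III. Hard-core potentials}, J. Math. Phys. \textbf{6} (1965).
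\bibitem{HSS} C.~Hainzl, F.~Saxler, R.~Seiringer, \emph{The Huang--Yang formula for a two-dimensional Fermi gas: upper bound}, arXiv:2606.03356.
\bibitem{HY} K.~Huang, C.~N.~Yang, \emph{Quantum-mechanical many-body problem with hard-sphere interaction}, Phys. Rev. \textbf{105}, 767 (1957).
\bibitem{LS1} A.~B.~Lauritsen, R.~Seiringer, \emph{Pressure of a dilute spin-polarized Fermi gas: Lower bound}, arXiv:2307.01113.
\bibitem{LS2} A.~B.~Lauritsen, R.~Seiringer, \emph{Pressure of a dilute spin-polarized Fermi gas: Upper bound}, arXiv:2407.05990.
\bibitem{LY57} T.~D.~Lee, C.~N.~Yang, \emph{Many-body problem in quantum mechanics and quantum statistical mechanics}, Phys. Rev. \textbf{105}, 1119 (1957).
\bibitem{LY59} T.~D.~Lee, C.~N.~Yang, \emph{Many-body problem in quantum statistical mechanics. II. Virial expansion for hard-sphere gas}, Phys. Rev. \textbf{116}, 25 (1959).
\bibitem{LSS} E.~H.~Lieb, R.~Seiringer, J.~P.~Solovej, \emph{Ground-state energy of the low-density Fermi gas}, Phys. Rev. A \textbf{71}, 053605 (2005).
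\bibitem{LSSY} E.~H.~Lieb, R.~Seiringer, J.~P.~Solovej, J.~Yngvason, \emph{The Mathematics of the Bose Gas and its Condensation}, Birkh\"auser (2005).
\bibitem{Mat} B.~Mat\'ern, \emph{Spatial Variation}, 2nd ed., Springer (1986).
\bibitem{Rob} D.~W.~Robinson, \emph{The Thermodynamic Pressure in Quantum Statistical Mechanics}, Springer (1971).
\bibitem{Rue} D.~Ruelle, \emph{Statistical Mechanics: Rigorous Results}, World Scientific (1999).
\bibitem{Sei} R.~Seiringer, \emph{The thermodynamic pressure of a dilute Fermi gas}, Commun. Math. Phys. \textbf{261}, 729 (2006).
\bibitem{Yin} J.~Yin, \emph{Free energies of dilute Bose gases: upper bound}, J. Stat. Phys. \textbf{141}, 683 (2010).
\end{thebibliography}

\end{document}
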